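\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16.5cm,totalheight=23.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\mathrm d}

\title{Generalised shear coordinates and the non-uniqueness\\ of lines of minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kerckhoff proved in 1992 that any two points of Teichm\"uller space lie on a line of minima. We show that this line is not always unique, for every closed surface of genus at least two. There are arbitrarily close pairs of points that are joined by two different lines of minima, and there are different lines of minima that are tangent to each other. The proof continues holonomies analytically in shear coordinates, in a way that resembles the description of three-dimensional spacetimes by Meusburger and Scarinci. This yields a second-order expansion of length functions on surfaces with two families of short geodesics, which reduces the problem to a quadratic equation.
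\end{abstract}

\section{Introduction}

\subsubsection*{Lines of minima in Teichm\"uller space}

Let $S$ be a closed oriented surface of genus $g\geq 2$. Each measured lamination $\lambda$ on $S$ has a length function $l_\lambda$ on the Teichm\"uller space $\cT(S)$. If $\lambda$ and $\mu$ fill the surface, then $l_\lambda+s\,l_\mu$ has a unique minimum for each $s>0$. These minima form a curve $\cL(\lambda,\mu)$, the line of minima of $\lambda$ and $\mu$.

Lines of minima were introduced by Kerckhoff \cite{Ke92} as counterparts in hyperbolic geometry of Teichm\"uller geodesics, and the two families of curves have much in common. Both are specified by filling pairs of projective laminations, and in both cases a point and one of the laminations determine the other lamination. D\'iaz and Series \cite{DS03} determined the limits of lines of minima in Thurston's boundary for rational and for uniquely ergodic laminations. Choi, Rafi and Series \cite{CRS1,CRS2} compared their short curves with those of Teichm\"uller geodesics and showed that they are uniform quasi-geodesics. See \cite{Se12} for a survey.

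By Teichm\"uller's theorem, two distinct points of $\cT(S)$ lie on exactly one Teichm\"uller geodesic. Kerckhoff proved the existence half of the corresponding statement: any two points lie on a line of minima. To our knowledge, the question whether this line is unique has been open since then.

\subsubsection*{Lines of minima, three-dimensional geometry and rigidity}

The question also has a three-dimensional meaning. Bonsante and Schlenker \cite{BS12} showed that a filling pair $(\lambda,\mu)$ determines a unique pair of flat maximal globally hyperbolic spacetimes with the same holonomy, one future complete and one past complete, whose associated laminations are $\lambda$ and $\mu$. The linear part of this holonomy is the minimum of $l_\lambda+l_\mu$. By work of Bonahon \cite{Bo05} and Series \cite{Se05}, the same point is the limit of the quasi-Fuchsian groups with bending laminations $(t\lambda,t\mu)$ as $t\to 0$.

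The main uniqueness problems for bending laminations have recently been solved affirmatively, by Dular and Schlenker \cite{DuS} in hyperbolic geometry and by Prosanov, Schlenker and Smith \cite{PSS} in anti-de Sitter geometry. Kerckhoff's problem asks for a different kind of rigidity, namely whether the laminations can be recovered, up to scale, from the linear holonomies of two flat spacetimes associated with $(\lambda,\mu)$ and $(\lambda,s\mu)$. The known comparisons with Teichm\"uller geodesics hold up to additive or multiplicative constants and do not decide this.

\subsubsection*{Non-uniqueness in terms of generalised shear coordinates}

This article answers the question in the negative. \emph{For every $g\geq 2$ there are pairs of distinct points of $\cT(S)$ that lie on two different lines of minima.} The two points can be chosen arbitrarily close to a fixed point of $\cT(S)$, so uniqueness fails even locally. There are also different lines of minima that are tangent at a point. In particular, lines of minima are not the geodesics of any smooth Riemannian or Finsler metric, or of any affine connection. The precise statement is Theorem \ref{thm:main}. The examples have a cyclic symmetry of order $g$, and we make no claim about generic pairs of points in $\cT(S)$.

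The method has a parallel in the work of Meusburger and Scarinci \cite{MS}. They write holonomies as products of elementary matrices in shear coordinates and let the coordinates take values in a commutative algebra $R_\Lambda$, so that one formula describes spacetimes of every curvature $\Lambda$. For $\Lambda=1$ this is the complex continuation of Bonahon \cite{Bo96}, and for $\Lambda=0$ it is a continuation to the dual numbers. The equations for lines of minima belong to the case $\Lambda=0$. We estimate the continuation for $\Lambda=1$, uniformly in the lamination, and transfer the estimate to $\Lambda=0$. The analyticity of lengths of laminations goes back to Kerckhoff \cite{Ke85}, and leading-order estimates in the thin part are used in \cite{DS03,CRS1}. What is needed here is the exact second-order term.

We apply this to surfaces with two families of thin collars, around which both laminations twist many times. To leading order the two families do not interact, and a line of minima does not depend on the ratio $\rho$ of the weights with which the laminations cross them. This ratio is fixed at second order by an equation of the form
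\[
\frac{\mathcal A}{\rho}\pm\mathcal B\rho=\text{const},\qquad \mathcal A,\mathcal B>0 .
\]
The sign is positive if each lamination twists in opposite directions in the two families of collars, and the equation can then have two positive solutions.

\section{Lines of minima and analytic continuation}

This section collects the facts on lines of minima and on generalised shear coordinates that are used later. For measured laminations and Thurston's compactification we refer to \cite{FLP,PH}.

\subsection{Lines of minima}

\subsubsection*{Length functions and their minima}

Denote by $\ML(S)$ the space of measured laminations and by $i$ the intersection number. The length $l_\lambda(h)$ is continuous on $\ML(S)\times\cT(S)$ and real analytic in $h$ \cite{Ke85}. Two laminations $\lambda,\mu$ \emph{fill} $S$ if $i(\lambda,\nu)+i(\mu,\nu)>0$ for all non-zero $\nu\in\ML(S)$.

\begin{theorem}[Kerckhoff \cite{Ke92}]\label{thm:kerckhoff}
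If $\lambda$ and $\mu$ fill $S$, then $l_\lambda+l_\mu$ has exactly one critical point $M(\lambda,\mu)\in\cT(S)$, which is its global minimum. The line of minima
\[
\cL(\lambda,\mu)=\{M(\lambda,s\mu): s>0\}
\]
is a properly embedded curve. Any two points of $\cT(S)$ lie on a line of minima.
\end{theorem}

Suppose that a finite group of mapping classes preserves $\lambda$ and $\mu$. By uniqueness, $\cL(\lambda,\mu)$ lies in the fixed locus of the group. Conversely, a critical point of the restriction of $l_\lambda+l_\mu$ to the fixed locus is a critical point on $\cT(S)$. Indeed, the differential takes the same value on a tangent vector and on its average over the group, and the average is tangent to the fixed locus. Symmetric lines of minima can therefore be computed inside the fixed locus.

\subsubsection*{Distinguishing two lines}

We will construct different pairs of laminations whose lines share two points. The following criterion ensures that the lines themselves are different.

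\begin{lemma}\label{lem:distinct}
Let $(\lambda,\mu)$ and $(\lambda',\mu')$ be filling pairs, where $\lambda$ is the stable lamination of a pseudo-Anosov map. If neither $\lambda'$ nor $\mu'$ is a multiple of $\lambda$, then $\cL(\lambda,\mu)\neq\cL(\lambda',\mu')$ as subsets of $\cT(S)$.
\end{lemma}

\begin{proof}
Put $h_s=M(\lambda,s\mu)$. We have $l_\lambda(h_s)\leq l_\lambda(h)+s\,l_\mu(h)$ for all $h$, and $\inf l_\lambda=0$. Hence $l_\lambda(h_s)\to 0$ as $s\to0$. So $h_s$ leaves every compact set, and each of its accumulation points in Thurston's boundary has zero intersection with $\lambda$. Only the multiples of $\lambda$ have this property. Thus $h_s\to[\lambda]$, and both $l_{\lambda'}(h_s)$ and $l_{\mu'}(h_s)$ tend to infinity. On the other hand, the minimising property shows that $\min(l_{\lambda'},l_{\mu'})$ is bounded on $\cL(\lambda',\mu')$ by the minimum of $l_{\lambda'}+l_{\mu'}$.
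\end{proof}

\subsection{Generalised shear coordinates}

\subsubsection*{The algebras $R_\Lambda$}

Following \cite{MS}, let $R_\Lambda=\R[\ell]/(\ell^2+\Lambda)$. The elementary matrices
\begin{equation}\label{eq:ET}
E(d)=\begin{pmatrix}e^{d/2}&0\\0&e^{-d/2}\end{pmatrix},\qquad
T(u)=\begin{pmatrix}\cosh\frac u2&\sinh\frac u2\\ \sinh\frac u2&\cosh\frac u2\end{pmatrix}
\end{equation}
are translations along two perpendicular geodesics of the hyperbolic plane. They make sense for $d,u\in R_\Lambda$, and so does every holonomy that is written as a product of such matrices.

For $\Lambda=0$, an analytic function $f$ of the coordinates continues as $f(x+\ell y)=f(x)+\ell\,\dd f_x(y)$. Thus $x=M(\lambda,\mu)$ if and only if the continuation of $l_\lambda+l_\mu$ is real at all $R_0$-valued points with real part $x$. For $\Lambda=1$ we have $R_\Lambda=\C$. By Cauchy's inequalities, a bound on the complex continuation of $f$ to a polydisc bounds all its derivatives at the centre, and hence the continuation to $R_0$.

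\subsubsection*{The two-point equations}

Choose coordinates on $\cT(S)$, or on a fixed locus as above. Let $x$ be a point, $V$ a non-zero constant vector field, $\delta\geq0$ and $\sigma>0$. For a filling pair $(\lambda,\mu)$ put $F=l_\lambda+l_\mu$ and consider the equations
\begin{equation}\label{eq:two}
\dd F_x=0,\qquad \int_0^1\dd(VF)_{x+t\delta V}\,\dd t+\sigma\,(\dd l_\mu)_{x+\delta V}=0 .
\end{equation}
For $\delta>0$ the integral equals $(\dd F_{x+\delta V}-\dd F_x)/\delta$, so \eqref{eq:two} states that
\[
x=M(\lambda,\mu),\qquad x+\delta V=M(\lambda,(1+\delta\sigma)\mu).
\]
For $\delta=0$, suppose that the Hessian of $F$ at $x$ is non-degenerate. By the implicit function theorem, \eqref{eq:two} then states that the curve $s\mapsto M(\lambda,s\mu)$ passes through $x$ at $s=1$ with velocity $V/\sigma$. We will find two solutions $(\lambda,\mu,\sigma)$ for $\delta=0$ that persist under perturbations of $(x,V,\delta)$.

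\section{A family of symmetric surfaces}\label{sec:family}

\subsection{Coordinates on the symmetric locus}

Let $\mathcal O$ be the torus with two cone points of angle $2\pi/g$. Its orbifold fundamental group is
\[
\langle A,B,C_1,C_2\mid [A,B]C_1C_2=C_1^g=C_2^g=1\rangle .
\]
The homomorphism to $\Z/g$ that sends $A,B,C_1,C_2$ to $0,0,1,-1$ defines a cyclic cover of $\mathcal O$ by a closed surface of Euler characteristic $2-2g$, which we identify with $S$. The Teichm\"uller space $\cT(\mathcal O)$ is the fixed locus of the deck group in $\cT(S)$. We identify laminations on $\mathcal O$ with their preimages in $S$. Lengths are measured on $\mathcal O$, which divides all length functions by $g$ and does not affect their minima.

Two disjoint simple closed geodesics $\gamma_1,\gamma_2$ of lengths $2a_1,2a_2$ cut $\mathcal O$ into two isometric annuli $P,P'$ with one cone point each. We use two kinds of arcs in each annulus, both perpendicular to the boundary. The \emph{seam}, of length $v$, joins $\gamma_1$ to $\gamma_2$. The \emph{loop}, of length $w$, joins $\gamma_2$ to itself and separates $\gamma_1$ from the cone point. For $g=2$ its geodesic representative passes through the cone point. The two feet of the loop lie at distance $\xi$ on either side of the foot of the seam.

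With $c=\cos(\pi/g)$, the trigonometry of pentagons gives
\begin{equation}\label{eq:trig}
\cosh v=\frac{c+\cosh a_1\cosh a_2}{\sinh a_1\sinh a_2},\qquad
\cosh\frac w2=\sinh a_1\sinh v,\qquad
\sinh\xi\,\sinh\frac w2=\cosh a_1 ,
\end{equation}
see Appendix \ref{app:trig}. Let $\tau_i$ be the shear along $\gamma_i$ between the feet of the two seams. We count $\tau_1$ positively \emph{to the right} and $\tau_2$ positively \emph{to the left}. Then $(a_1,\tau_1,a_2,\tau_2)$ are global coordinates on $\cT(\mathcal O)$.

\subsection{Laminations and their holonomies}

\subsubsection*{Weights and twisting numbers}

For $0<m_1<m_2$ and $n_1,n_2\in\R$, let $\lambda(m_1,m_2,n_1,n_2)$ be the lamination that crosses $\gamma_i$ with weight $m_i$ and has Dehn--Thurston twist coordinate $n_im_i$ along $\gamma_i$ \cite{PH}. Twists are counted with the same signs as the shears. This lamination depends continuously on its parameters, and the ratio $m_1/m_2$ is an invariant of its projective class. In each of $P,P'$ it consists of a band of weight $m_1$ parallel to the seam and a band of weight $(m_2-m_1)/2$ parallel to the loop.

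To describe how the bands are joined, label the strands that arrive at $\gamma_i$ from either side by $\theta\in\R/m_i\Z$, with the seam band centred at $\theta=0$. Lift the labels to $\R$, and let $X_i(\theta)$ be the position on the universal cover of $\gamma_i$ of the foot of the arc that carries the strand $\theta$. Then $X_i$ is a step function with $X_i(0)=0$. Its jumps are
\begin{align*}
X_1&:\quad 2a_1\ \text{ at }\ \tfrac12m_1+m_1\Z,\\
X_2&:\quad \xi\ \text{ at }\ \pm\tfrac12m_1+m_2\Z,\qquad 2a_2-2\xi\ \text{ at }\ \tfrac12m_2+m_2\Z .
\end{align*}
The strand $\theta$ in $P$ is joined to the strand $\theta+n_im_i$ in $P'$. Between the feet of the corresponding arcs it slides along $\gamma_i$ by
\begin{equation}\label{eq:slide}
u_i(\theta)=\tau_i+X_i(\theta+n_im_i)-X_i(\theta),
\end{equation}
to the right if $i=1$ and to the left if $i=2$. These directions do not depend on the sense in which the strand is traversed.

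If the parameters are rational, a multiple of $\lambda$ is a multicurve with one strand for each unit interval of labels. Each of its components alternates between arcs and slides, so its holonomy is conjugate to a product
\begin{equation}\label{eq:hol}
E(d_N)T(u^{(N)})\cdots E(d_1)T(u^{(1)}).
\end{equation}
Here each $d_k$ is $v$ or $w$, and each $u^{(k)}$ is a value of $-u_1$ or of $u_2$.

\begin{lemma}\label{lem:fill}
If $|n_1-n_1'|$ and $|n_2-n_2'|$ exceed a constant depending only on $g$, then the laminations $\lambda(m_1,m_2,n_1,n_2)$ and $\lambda(m_1',m_2',n_1',n_2')$ fill $S$.
\end{lemma}

\begin{proof}
Suppose that a non-zero $\nu\in\ML(S)$ has zero intersection with both. If two laminations with zero intersection cross the same closed curve, their twisting numbers about it differ by a bounded amount. The twisting numbers of our two laminations about a lift of $\gamma_i$ differ by at least $|n_i-n_i'|/g$, up to a bounded error. Hence $\nu$ crosses no lift of $\gamma_1$ or $\gamma_2$. Each component of $\nu$ is therefore one of these lifts or lies in a complementary piece. But both laminations cross all the lifts, and both contain arcs parallel to all lifts of the seams, which cut the pieces into discs. This is a contradiction.
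\end{proof}

\subsubsection*{Mean and variance of the slides}

The mean of $u_i$ over a period is $\bar u_i=\tau_i+2a_in_i$. We also need
\[
\mathrm{Var}_i=\int_0^{m_i}(u_i-\bar u_i)^2\,\dd\theta .
\]
Let $f_i$ be the distance from $n_i$ to $\Z$. Up to a sign, an additive constant and a shift of $\theta$, the function $u_i(\theta)$ is the sum of the jumps of $X_i$ in a window of length $f_im_i$ starting at $\theta$. Two jumps at distance $r$ lie in the same window for a set of $\theta$ of measure $\max(f_im_i-r,0)$. Assume that
\begin{equation}\label{eq:window}
\frac{m_1}{m_2}\leq f_2\leq\frac12\Big(1-\frac{m_1}{m_2}\Big).
\end{equation}
Then the only distinct jumps of $X_2$ that share a window are the two jumps of size $\xi$ at distance $m_1$. Expanding the squares gives
\begin{equation}\label{eq:var}
\mathrm{Var}_1=4m_1a_1^2f_1(1-f_1),\qquad
\mathrm{Var}_2=4m_2\big[f_2\,\xi^2+f_2(a_2-\xi)^2-f_2^2a_2^2\big]-2m_1\xi^2 .
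\end{equation}

\section{Analytic continuation of length functions}

\subsection{Complex holonomies}

We now let the entries of \eqref{eq:hol} be complex. When the arcs are long, the matrices $E(d_k)$ are nearly of rank one, and the leading eigenvalue can be expanded as in the transfer matrix method for spin chains.

\begin{lemma}\label{lem:chain}
Let $d_k,u^{(k)}\in\C$, $k\in\Z/N$, satisfy $|e^{-d_k}|\leq\varkappa\leq\frac1{10}$ and $|\mathrm{Im}\,u^{(k)}|<\frac\pi2$. Put $t^{(k)}=\tanh(u^{(k)}/2)$. Then \eqref{eq:hol} has an eigenvalue $e^{l/2}$, where $l$ is holomorphic in the parameters and
\[
l=\sum_{k}\Big(d_k+2\log\cosh\frac{u^{(k)}}2+2e^{-d_k}\,t^{(k)}t^{(k+1)}\Big)+O(N\varkappa^2),
\]
with an absolute constant in the error term. For real parameters, $l$ is the translation length.
\end{lemma}

\begin{proof}
For $t=\tanh(u/2)$ we have
\[
E(d)T(u)\binom1z=e^{d/2}\cosh\frac u2\,(1+tz)\binom1{z'},\qquad z'=e^{-d}\,\frac{t+z}{1+tz}.
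\]
As $|t^{(k)}|\leq1$, each of the maps $z\mapsto z'$ sends the disc $|z|\leq2\varkappa$ into the disc $|z|\leq\frac32\varkappa$. So there is a unique periodic orbit $(z_k)$ in this disc, and it depends holomorphically on the parameters. It gives an eigenvector with
\[
l=\sum_k\Big(d_k+2\log\cosh\frac{u^{(k)}}2+2\log\big(1+t^{(k)}z_k\big)\Big).
\]
Now insert $z_{k+1}=e^{-d_k}t^{(k)}+O(\varkappa^2)$. For real parameters $e^{l/2}>1$, so this is the larger eigenvalue.
\end{proof}

\subsection{The second-order expansion}

\subsubsection*{Rescaled coordinates}

Fix $K=400$. From now on $\ep$ is a small positive number with $1/\ep\in\Z+\frac14$, so that $K/\ep$ is an integer. We rescale the lengths and the twisting numbers by
\begin{equation}\label{eq:scale}
2a_1=\frac{\ep L_1}{K},\qquad 2a_2=\ep L_2,\qquad n_1=\frac{KN_1}{\ep},\qquad n_2=\frac{N_2}{\ep}.
\end{equation}
The mean slides become $\bar u_i=\tau_i+N_iL_i$. Let $p$ be the positive solution of $p\tanh p=1$. It satisfies $p>1.19$, because $1.19\tanh1.19<1$. We work near the point
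\[
x_0:\qquad L_1=L_2=2p,\qquad\tau_1=\tau_2=0,
\]
and denote by $D\subset\C^4$ the polydisc of radius $\frac14$ about $x_0$ in the coordinates $(L_1,\tau_1,L_2,\tau_2)$.

The contribution of a single collar is described by the functions
\begin{equation}\label{eq:GH}
G_N(L,\tau)=-2\log L+2\log\cosh\frac{\tau+NL}2,\qquad H_N(L,\tau)=L\tanh\frac{\tau+NL}2 .
\end{equation}
They are related by continuing the twisting number to the dual numbers: $G_{N+\ell}=G_N+\ell H_N$. We write $G_\pm,H_\pm$ for $N=\pm1$, and an upper index $(i)$ indicates evaluation at $(L_i,\tau_i)$.

\subsubsection*{The expansion}

\begin{proposition}\label{prop:expansion}
Fix $R>0$ and a compact interval $I\subset(0,\frac14)$. Consider the laminations $\lambda$ with $m_2\leq2$, $m_1/m_2\in I$ and $|N_i\mp1|\leq R\ep^2$, with the same sign for $i=1,2$. For small $\ep$, the function $l_\lambda$ continues holomorphically to $D$, the continuation depends continuously on $\lambda$, and
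\begin{equation}\label{eq:expansion}
\begin{split}
l_\lambda=\mathrm{const}&+m_1G^{(1)}_{N_1}+m_2G^{(2)}_{N_2}\\
&+\ep^2\Big(m_1Q_1+m_2Q_2^\pm+\alpha\,m_2L_1^2-\beta\,m_1H^{(1)}_\pm H^{(2)}_\pm\Big)+O(\ep^3)
\end{split}
\end{equation}
uniformly in $\lambda$ and on $D$. Here the constant does not depend on the point of $D$,
\[
\alpha=\frac1{4K^2(1+c)},\qquad\beta=\frac1{2K(1+c)},
\]
and $Q_1(L_1)$, $Q_2^\pm(L_2,\tau_2)$ are holomorphic functions that do not depend on $\ep$, $m_i$ or $N_i$.
\end{proposition}

\begin{proof}
Formulas \eqref{eq:trig} continue $v,w,\xi$ holomorphically to $D$. By Appendix \ref{app:trig}, they satisfy
\begin{gather}
e^{-v}=\frac{a_1a_2}{2(1+c)}+O(\ep^4),\qquad \xi=\frac{a_2}{1+c}+O(\ep^3),\qquad 2e^{-w}=\frac{\xi^2}2+O(\ep^4),\label{eq:a1}\\
w=c_0-2\log a_2+\frac{a_1^2}{1+c}+c_1a_2^2+O(\ep^4),\label{eq:a2}\\
2v-w=-2\log\sinh a_1+2e^{-w}+O(\ep^4),\label{eq:a3}
\end{gather}
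where $c_0,c_1$ depend only on $g$. Moreover $u_i=\bar u_i+O(\ep)$, and so $|\mathrm{Im}\,u_i|<\frac\pi2$ on $D$.

Suppose first that $\lambda$ has rational parameters, and put $t_i=\tanh(\bar u_i/2)$. Apply Lemma \ref{lem:chain}, with $\varkappa=O(\ep^2)$, to each component of $\lambda$ and add the results with their weights. The seams have total weight $2m_1$ and the loops have total weight $m_2-m_1$. A seam lies between a slide to the right and a slide to the left, and a loop lies between two slides to the left. Hence
\[
l_\lambda=2m_1v+(m_2-m_1)w+\sum_{i=1}^2\int_0^{m_i}2\log\cosh\frac{u_i}2\,\dd\theta
-4m_1e^{-v}t_1t_2+2(m_2-m_1)e^{-w}t_2^2+O(\ep^3).
\]
Taylor expansion about the mean gives
\[
\int_0^{m_i}2\log\cosh\frac{u_i}2\,\dd\theta=2m_i\log\cosh\frac{\bar u_i}2+\frac{1-t_i^2}4\,\mathrm{Var}_i+O(\ep^3).
\]
By \eqref{eq:scale} and the choice of $\ep$, we have $f_1=O(\ep)$ and $f_2=\frac14+O(\ep)$. Thus \eqref{eq:window} holds for small $\ep$, and \eqref{eq:var} applies. In particular $\mathrm{Var}_1=O(\ep^3)$.

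The coefficient of $m_1$ in $l_\lambda$ is therefore
\[
\Big[2v-w-2e^{-w}t_2^2-\tfrac12(1-t_2^2)\,\xi^2\Big]+2\log\cosh\frac{\bar u_1}2-4e^{-v}t_1t_2 .
\]
By \eqref{eq:a1}, the last two terms in the bracket add up to $-2e^{-w}+O(\ep^4)$. By \eqref{eq:a3}, the whole bracket equals
\begin{equation}\label{eq:cancel}
-2\log\sinh a_1+O(\ep^4)=-2\log a_1-\tfrac13a_1^2+O(\ep^4).
\end{equation}
So the coefficient of $m_1$ is $\mathrm{const}+G^{(1)}_{N_1}+\ep^2\big(Q_1-\beta H^{(1)}_{N_1}H^{(2)}_{N_2}\big)+O(\ep^4)$, where $Q_1=-L_1^2/(12K^2)$. The coefficient of $m_2$ is
\[
w+2\log\cosh\frac{\bar u_2}2+2e^{-w}t_2^2+(1-t_2^2)\big[f_2\,\xi^2+f_2(a_2-\xi)^2-f_2^2a_2^2\big].
\]
By \eqref{eq:a1} and \eqref{eq:a2}, it equals $\mathrm{const}+G^{(2)}_{N_2}+a_1^2/(1+c)$ plus $\ep^2$ times a function of $(L_2,\tau_2,N_2,f_2)$, up to $O(\ep^4)$. In the terms of order $\ep^2$ we may replace $N_i$ by $\pm1$ and $f_2$ by $\frac14$, at the cost of an error $O(\ep^3)$. This proves \eqref{eq:expansion} for rational parameters.

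Now fix $\ep$ and approximate a general $\lambda$ by rational laminations, enlarging $R$ and $I$ slightly. Their continued length functions are uniformly bounded on $D$ and converge to $l_\lambda$ at the real points. By Vitali's theorem they converge locally uniformly on $D$, and the estimate passes to the limit. The same argument shows that the continuation is continuous in $\lambda$.
\end{proof}

By Cauchy's inequalities, \eqref{eq:expansion} can be differentiated near $x_0$, and the error remains $O(\ep^3)$.

The cancellation in \eqref{eq:cancel} is the key point of the proof. Because of it, the strands that cross $\gamma_1$ affect the coordinates $(L_2,\tau_2)$ at order $\ep^2$ only through the product $H^{(1)}H^{(2)}$. The sign of this term is determined by the relative direction of twisting.

\section{Lines of minima through two points}

\subsection{The equations for a single collar}

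We first consider \eqref{eq:two} for one collar, with $\delta=0$ and $V=\partial_\tau$. Put
\[
q=1-p^{-2}>0,\qquad\sigma_0=pq .
\]
For two functions $\phi,\psi$ of $(L,\tau)$, which play the roles of $l_\lambda$ and $l_\mu$, the left-hand sides of \eqref{eq:two} with $\sigma=\sigma_0$ form the vector
\[
\cC(\phi,\psi)=\Big(\partial_\tau(\phi+\psi),\ \ \partial_L(\phi+\psi),\ \ \partial_\tau^2(\phi+\psi)+\sigma_0\partial_\tau\psi,\ \ \partial_L\partial_\tau(\phi+\psi)+\sigma_0\partial_L\psi\Big)\in\R^4,
\]
evaluated at $(2p,0)$. The derivatives listed in Appendix \ref{app:der} give $\cC(G_+,G_-)=0$. Varying the two twisting numbers, the weight of the second lamination and $\sigma$ changes this vector in the directions
\begin{align*}
e_1&=\cC(H_+,0)=\big(\sigma_0,\ p,\ -q,\ -\tfrac q2\big),&
e_2&=\cC(0,H_-)=\big(\sigma_0,\ -p,\ q+\sigma_0^2,\ -\tfrac q2-p\sigma_0\big),\\
e_3&=\cC(0,G_-)=\big(-\tfrac1p,\ 0,\ -\tfrac q2,\ -\tfrac q2\big),&
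e_4&=\big(0,\ 0,\ -\tfrac1p,\ 0\big).
\end{align*}
The vectors $e_1+e_2$ and $e_3$ are not proportional, since their first and last entries have opposite signs in one case and equal signs in the other. Both have vanishing second entry, while $e_1$ does not. Thus $e_1,e_2,e_3$ are independent. Substitution shows that they are annihilated by the linear form
\[
\Pi(y_1,y_2,y_3,y_4)=y_3-\frac{\sigma_0}2\,y_1+\frac{2q+\sigma_0^2}{2p}\,y_2 .
\]
This proves the following lemma.

\begin{lemma}\label{lem:Pi}
The vectors $e_1,e_2,e_3$ form a basis of $\ker\Pi$, and $\Pi(e_4)=-1/p$.
\end{lemma}

\subsection{The coupled equations}

\subsubsection*{The limit system}

We now consider \eqref{eq:two} on $\cT(\mathcal O)$, in the coordinates $(L_1,\tau_1,L_2,\tau_2)$, with
\[
x=x_0,\qquad\delta=0,\qquad V=V_0:=(1+\ep^2\eta)\,\partial_{\tau_1}+\partial_{\tau_2}.
\]
The real number $\eta$ will be chosen below. The unknown is
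\[
\zeta=(\rho,\dot\sigma,\dot N_1,\dot N_1',\dot r_1,\dot N_2,\dot N_2',\dot r_2)\in(0,\tfrac14)\times\R^7 .
\]
It determines $\sigma=\sigma_0+\ep^2\dot\sigma$ and two laminations, with parameters
\begin{align*}
\lambda_\zeta&:\quad(m_1,m_2)=(\rho,1),&&N_i=1+\ep^2\dot N_i,\\
\mu_\zeta&:\quad m_i'=(1+\ep^2\dot r_i)\,m_i,&&N_i'=-1+\ep^2\dot N_i' .
\end{align*}
For $\zeta$ in a compact set and small $\ep$, both satisfy the hypotheses of Proposition \ref{prop:expansion}, and they fill $S$ by Lemma \ref{lem:fill}.

Let $\cE_i(\zeta)\in\R^4$ consist of the $\dd\tau_i$- and $\dd L_i$-components of the two left-hand sides of \eqref{eq:two}, ordered as in $\cC$ and divided by $m_i\ep^2$. The map $\cE=(\cE_1,\cE_2)$ is continuous in $\zeta$. We insert \eqref{eq:expansion}. The terms of order one cancel because $\cC(G_+,G_-)=0$. Hence $\cE_i$ converges as $\ep\to0$, uniformly on compact sets, to
\begin{equation}\label{eq:limit}
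\cE_i^0(\zeta)=\dot N_ie_1+\dot N_i'e_2+\dot r_ie_3+\dot\sigma e_4+W_i(\rho).
\end{equation}
The vectors $W_i$ collect the second line of \eqref{eq:expansion} and the contribution of $\eta$.

For $i=1$, the terms $m_1Q_1$ and $-\beta m_1H^{(1)}H^{(2)}$ are proportional to $m_1$. After division by $m_1$ they give a vector $W_1^0$ that is independent of $\zeta$ and $\eta$. The term $m_2Q_2^\pm$ does not involve $(L_1,\tau_1)$. The remaining term and the change in $V$ give
\[
W_1(\rho)=W_1^0+\frac\alpha\rho\,\cC(L^2,L^2)+\eta\,(0,0,q,0).
\]
For $i=2$, the term $m_2Q_2^\pm$ gives a constant vector $W_2^0$, and the only other term that involves $(L_2,\tau_2)$ is the product $H^{(1)}H^{(2)}$. At $(2p,0)$ we have $H_\pm=\pm2$, $\partial_\tau H_\pm=\sigma_0$ and $\partial_LH_\pm=\pm p$. Therefore
\[
W_2(\rho)=W_2^0-\beta\rho\,\big(2e_1-2e_2+(0,0,2\sigma_0^2,0)\big),
\]
where the last vector arises when the component $\partial_{\tau_1}$ of $V$ acts on the factor $H^{(1)}$. Applying $\Pi$, we obtain
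\begin{align*}
\Pi(W_1)&=\Pi(W_1^0)+q\eta+\frac{\mathcal A}\rho,&\mathcal A&=4\alpha\,(2q+\sigma_0^2)>0,\\
\Pi(W_2)&=\Pi(W_2^0)-\mathcal B\rho,&\mathcal B&=2\beta\sigma_0^2>0 .
\end{align*}

\subsubsection*{The quadratic equation}

By Lemma \ref{lem:Pi}, the equation $\cE_i^0=0$ is equivalent to $\dot\sigma=p\,\Pi(W_i)$ together with three equations that determine $\dot N_i,\dot N_i',\dot r_i$. Both collars share the same $\dot\sigma$. The system $\cE^0=0$ thus reduces to
\begin{equation}\label{eq:quadratic}
\frac{\mathcal A}\rho+\mathcal B\rho=\Pi(W_2^0)-\Pi(W_1^0)-q\eta .
\end{equation}
The left-hand side is smallest at $\rho_*=\sqrt{\mathcal A/\mathcal B}$. Since $p^2>1.4$, we have
\[
\rho_*^2=\frac{2q+\sigma_0^2}{K\sigma_0^2}=\frac{p^2+1}{K(p^2-1)}<\frac6{400}<\frac1{64}.
\]
Choose $\eta$ so that the right-hand side of \eqref{eq:quadratic} equals $\frac52\sqrt{\mathcal{AB}}$. Then \eqref{eq:quadratic} has the two simple roots $\frac12\rho_*$ and $2\rho_*$, and both lie in $(0,\frac14)$. This proves the following proposition.

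\begin{proposition}\label{prop:zeros}
For a suitable $\eta$, the map $\cE^0:(0,\frac14)\times\R^7\to\R^8$ has two non-degenerate zeros $\zeta^-$ and $\zeta^+$, with $\rho=\frac12\rho_*$ and $\rho=2\rho_*$ respectively.
\end{proposition}

\subsection{Non-uniqueness}

Non-degenerate zeros persist under small continuous perturbations. We can therefore pass from the limit system to the actual length functions, and then from tangent vectors to pairs of points.

\begin{theorem}\label{thm:main}
Let $S$ be a closed oriented surface of genus $g\geq2$. There are a point $x_0\in\cT(\mathcal O)\subset\cT(S)$ and an open set $\cU\subset\cT(\mathcal O)\times\cT(\mathcal O)$ of pairs of distinct points, with $(x_0,x_0)$ in its closure, such that the following hold.
\begin{enumerate}
\item Every pair in $\cU$ lies on two lines of minima $\cL(\lambda,\mu)$ and $\cL(\lambda',\mu')$, where neither $\lambda'$ nor $\mu'$ is a multiple of $\lambda$ or of $\mu$.
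\item For a dense set of pairs in $\cU$, the two lines can be chosen to be different subsets of $\cT(S)$.
\item Every neighbourhood of $x_0$ contains a point at which two different lines of minima have the same oriented tangent.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose small closed balls $B^\pm$ about $\zeta^\pm$, with disjoint ranges of $\rho$, that contain no other zeros of $\cE^0$. On each ball $\cE^0$ has degree $\pm1$ at zero. So every continuous map that is uniformly close enough to $\cE^0$ on $B^-\cup B^+$ has a zero in each ball.

Fix $\ep$ so small that $\cE$, and every map sufficiently close to $\cE$, has this property. We also require that $\sigma>0$ on $B^-\cup B^+$, and that the ranges of $m_1/m_2$ and $m_1'/m_2'$ over $B^-$ are disjoint from those over $B^+$. Finally, the Hessian of $G_++G_-$ at $(2p,0)$ is positive definite by Appendix \ref{app:der}. By \eqref{eq:expansion} we may therefore require that, for $\zeta\in B^-\cup B^+$ and $s$ near $1$, the Hessian of $l_{\lambda_\zeta}+s\,l_{\mu_\zeta}$ on $\cT(\mathcal O)$ is positive definite near $x_0$.

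With $\ep$ fixed, the left-hand sides of \eqref{eq:two} are jointly continuous in $(\zeta,x,V,\delta)$, by Proposition \ref{prop:expansion}. Hence there are an open neighbourhood $\mathcal N$ of $(x_0,V_0)$ and $\delta_0>0$ such that \eqref{eq:two} has a solution in $B^-$ and a solution in $B^+$ whenever $(x,V)\in\mathcal N$ and $0\leq\delta<\delta_0$. The laminations of each solution fill $S$ and are invariant under the deck group. By Theorem \ref{thm:kerckhoff} and the discussion following it, the critical points described by \eqref{eq:two} are minima on the whole of $\cT(S)$. Put
\[
\cU=\{(x,x+\delta V):(x,V)\in\mathcal N,\ 0<\delta<\delta_0\}.
\]
This set is open. Each pair in it lies on the lines of both solutions, and their laminations are distinguished by the ratios of their weights. This proves the first statement.

For the other two statements, fix $(x,V)\in\mathcal N$ and $\delta\in[0,\delta_0)$, and let $(\lambda,\mu,\sigma)$ be a solution in $B^-$. Stable laminations of pseudo-Anosov maps are dense in the space of measured laminations on the twice-punctured torus obtained by removing the cone points from $\mathcal O$. A power of each such map lifts to $S$. The lift is pseudo-Anosov, because its singularities over the cone points have at least $g\geq2$ prongs. So we can approximate $\lambda$ by an invariant lamination $\hat\lambda$ that is the stable lamination of a pseudo-Anosov map of $S$.

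Put $\hat x=M(\hat\lambda,\mu)$ and
\[
\hat V=\frac{M(\hat\lambda,(1+\delta\sigma)\mu)-\hat x}{\delta}\quad\text{if }\delta>0,\qquad
\hat V=\sigma\,\frac{\dd}{\dd s}\Big|_{s=1}M(\hat\lambda,s\mu)\quad\text{if }\delta=0 .
\]
As the Hessians are positive definite, $(\hat x,\hat V)$ tends to $(x,V)$ when $\hat\lambda$ tends to $\lambda$. In particular we may assume $(\hat x,\hat V)\in\mathcal N$. By construction, $(\hat\lambda,\mu,\sigma)$ solves \eqref{eq:two} for $(\hat x,\hat V,\delta)$. These equations also have a solution $(\lambda',\mu',\sigma')$ in $B^+$. The ratios of the weights show that neither $\lambda'$ nor $\mu'$ is a multiple of $\hat\lambda$. By Lemma \ref{lem:distinct},
\[
\cL(\hat\lambda,\mu)\neq\cL(\lambda',\mu').
\]
If $\delta>0$, both lines contain $\hat x$ and $\hat x+\delta\hat V$, which proves the second statement. If $\delta=0$, both pass through $\hat x$ in the direction $\hat V$, which proves the third.
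\end{proof}

A maximal geodesic of a smooth Riemannian or Finsler metric, or of an affine connection, is determined by a point and an oriented tangent direction. Since lines of minima are properly embedded, the third statement shows that no such structure on $\cT(S)$ has all lines of minima as its unparametrised geodesics.

\appendix

\section{Trigonometry of the annuli}\label{app:trig}

Each of the annuli $P,P'$ is the double of a pentagon with four right angles and one angle $\pi/g$. The three sides not adjacent to this angle have lengths $a_1,v,a_2$. The first formula in \eqref{eq:trig} is the standard relation for such a pentagon \cite[Chapter 2]{Bu}. Half of the loop cuts off a right-angled pentagon with consecutive sides $a_1,v,\xi,w/2$. In a right-angled pentagon, the hyperbolic cosine of a side is the product of the hyperbolic sines of the two sides not adjacent to it. This gives the other two formulas.

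Eliminating $v$ from the first two formulas yields
\begin{align*}
\sinh^2\frac w2\,\sinh^2a_2&=c^2+2c\cosh a_1\cosh a_2+\cosh^2a_1\\
&=(1+c)^2+(1+c)\,a_1^2+c\,a_2^2+O(\ep^4).
\end{align*}
Since $w=\log\big(4\sinh^2\frac w2\big)+2e^{-w}+O(e^{-2w})$, this implies \eqref{eq:a2} and $e^{-w}=\frac14a_2^2/(1+c)^2+O(\ep^4)$. Together with the first and third formulas in \eqref{eq:trig}, it also gives \eqref{eq:a1}. Finally, the logarithm of the second formula reads
\[
2v-w=-2\log\sinh a_1+2\log(1+e^{-w})-2\log(1-e^{-2v}),
\]
which gives \eqref{eq:a3}. All these expansions hold uniformly for complex $(L_1,L_2)$ in the polydisc $D$.

\section{Derivatives at the base point}\label{app:der}

With $t=\tanh\frac12(\tau+NL)$, the functions \eqref{eq:GH} satisfy
\[
\partial_\tau G_N=t,\qquad\partial_LG_N=-\frac2L+Nt,\qquad H_N=Lt,\qquad
\partial_\tau t=\frac{1-t^2}2,\qquad\partial_Lt=\frac{N(1-t^2)}2 .
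\]
At $(L,\tau)=(2p,0)$ and $N=\pm1$ we have $t=\pm1/p$ and $1-t^2=q$. This gives the values
\[
\begin{array}{c|cccc}
&\partial_\tau&\partial_L&\partial_\tau^2&\partial_L\partial_\tau\\ \hline
G_\pm&\pm1/p&0&q/2&\pm q/2\\
H_\pm&pq&\pm p&\mp q&-q/2
\end{array}
\]
and $\partial_L^2G_\pm=\frac12$. In particular, the Hessian of $G_++G_-$ in the coordinates $(L,\tau)$ is $\mathrm{diag}(1,q)$.

\begin{thebibliography}{99}

\bibitem{Bo96} F.~Bonahon, Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form, \emph{Ann. Fac. Sci. Toulouse Math.} (6) 5 (1996), 233--297.

\bibitem{Bo05} F.~Bonahon, Kleinian groups which are almost Fuchsian, \emph{J. Reine Angew. Math.} 587 (2005), 1--15.

\bibitem{BS12} F.~Bonsante and J.-M.~Schlenker, Fixed points of compositions of earthquakes, \emph{Duke Math. J.} 161 (2012), 1011--1054.

\bibitem{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

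\bibitem{CRS1} Y.-E.~Choi, K.~Rafi and C.~Series, Lines of minima and Teichm\"uller geodesics, \emph{Geom. Funct. Anal.} 18 (2008), 698--754.

\bibitem{CRS2} Y.-E.~Choi, K.~Rafi and C.~Series, Lines of minima are uniformly quasigeodesic, \emph{Pacific J. Math.} 237 (2008), 21--44.

\bibitem{DS03} R.~D\'iaz and C.~Series, Limit points of lines of minima in Thurston's boundary of Teichm\"uller space, \emph{Algebr. Geom. Topol.} 3 (2003), 207--234.

\bibitem{DuS} B.~Dular and J.-M.~Schlenker, Convex co-compact hyperbolic manifolds are determined by their pleating lamination, preprint, 2024.

\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67, 1979.

\bibitem{Ke85} S.~Kerckhoff, Earthquakes are analytic, \emph{Comment. Math. Helv.} 60 (1985), 17--30.

\bibitem{Ke92} S.~Kerckhoff, Lines of minima in Teichm\"uller space, \emph{Duke Math. J.} 65 (1992), 187--213.

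\bibitem{MS} C.~Meusburger and C.~Scarinci, Generalised shear coordinates on the moduli spaces of three-dimensional spacetimes, arXiv:1402.2575.

\bibitem{PH} R.~Penner with J.~Harer, \emph{Combinatorics of train tracks}, Annals of Mathematics Studies 125, Princeton University Press, 1992.

\bibitem{PSS} R.~Prosanov, J.-M.~Schlenker and G.~A.~Smith, On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary, arXiv:2610.05506.

\bibitem{Se05} C.~Series, Limits of quasi-Fuchsian groups with small bending, \emph{Duke Math. J.} 128 (2005), 285--329.

\bibitem{Se12} C.~Series, Kerckhoff's lines of minima in Teichm\"uller space, in \emph{Handbook of Teichm\"uller theory}, Vol.~III, European Mathematical Society, 2012.

\end{thebibliography}

\end{document}
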